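# A sharp quantitative form of Hrushovski's Lie model theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hrushovski proved that every approximate subgroup is modelled by a quasi-homomorphism to a connected Lie group, with errors in a Euclidean normal subgroup $\mathbb R^N$. His theorem gives no bound on the dimensions. We show that a $K$-approximate subgroup has a model $L\times\mathbb Z^r$ with $2^{d}\max\{1,2r\}\le K$, where $d$ is the noncompact dimension of $L$. Hence one can take $N\le\lfloor K/2\rfloor$, and this is optimal for every odd $K$. We also lower the exponent $12$ in Hrushovski's locally compact model theorem to $2$.

## 1. Introduction

Throughout, $\Lambda$ is a *$K$-approximate subgroup* generating a group $G$. That is, $1\in\Lambda=\Lambda^{-1}$ and $\Lambda^2\subset F\Lambda$ for some $F\subset G$ with $|F|\le K$. No finiteness or amenability is assumed. A subset of $G$ is *bounded* if it lies in some $\Lambda^n$, or equivalently in finitely many left translates of $\Lambda$.

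Let $H$ be a locally compact group, and let $\Delta\ni1$ be a compact, symmetric, conjugation-invariant subset. A *quasi-homomorphism with error set $\Delta$* is a map $f:\Gamma\to H$ with $f(1)=1$ whose *defects*
$$\delta(g,h)=f(h)^{-1}f(g)^{-1}f(gh)$$
lie in $\Delta$. It is a *quasi-model* of $\Lambda$ if:

* $\Gamma\le G$, and finitely many left cosets of $\Gamma$ cover $\Lambda$;
* a set $E\subset\Gamma$ is bounded exactly when $f(E)$ is precompact.

Equivalently, $f^{-1}(U\Delta)$ is commensurable with $\Lambda$ for every compact neighbourhood $U$ of $1$.

A closed normal subgroup isomorphic to $\mathbb R^N$ is *rigid* if conjugation preserves a Euclidean norm on it. For a connected Lie group $L$, let $d(L)$ be the codimension of a maximal compact subgroup.

### Previous results

Hrushovski proved the following two theorems.

* [H, Theorem 4.2] There is a quasi-model defined on all of $G$, with second countable target and $f^{-1}(\Delta)\subset\Lambda^{12}$. He asks how far $12$ can be improved.
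* [H, Theorem 5.16] There is a quasi-model into a connected Lie group $\mathsf L$, with error set in a rigid subgroup $A\cong\mathbb R^N$. One may require that $\mathsf L$ have no nontrivial compact normal subgroup and that $\Gamma$ have dense image in $\mathsf L/A$.

Thus $\Lambda$ is described by a homomorphism to a Lie group and $N$ real quasimorphisms. Krupiński and Pillay [KP] reproved the existence of quasi-models by topological dynamics. They and Machado [Ma] also obtained universality statements. These results do not bound $N$ or $\dim\mathsf L$.

The dimension bounds known to me require an invariant measure or a substitute for one:

* Breuillard, Green and Tao [BGT, Theorem 10.10] obtain dimension at most $6\log_2K$ for pseudofinite approximate groups.
* Rodriguez Fanlo [RF, Theorem 3.32] obtains an ineffective bound for near-subgroups.
* An, Jing, Tran and Zhang [AJTZ] treat connected unimodular groups containing a compact set of measure doubling less than $K$. Modulo a compact normal subgroup, the dimension is at most $k(k+1)/2$, where $k=\lfloor\log_2K\rfloor$.

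### New results

**Theorem A.** *Every $K$-approximate subgroup has a quasi-model $f:\Gamma\to L\times\mathbb Z^r$, with $L$ a connected Lie group without nontrivial compact normal subgroups, such that*
$$2^{d(L)}\max\{1,2r\}\le K.$$
*The error set lies in $V\times\mathbb Z^r$ for a rigid subgroup $V$ of $L$, and $\Gamma$ has dense image in $L/V$.*

**Corollary.** *In [H, Theorem 5.16] one can take $\mathsf L=L\times\mathbb R^r$, where, with $k=\lfloor\log_2K\rfloor$,*
$$d(L)\le k,\qquad \dim L\le k(k+1)/2,\qquad N\le d(\mathsf L)\le\lfloor K/2\rfloor .$$
*If $K\ge20$, then also $\dim\mathsf L\le\lfloor K/2\rfloor$.*

*Proof.* Take $A=V\times\mathbb R^r$ and put $d=d(L)$. Then $N\le d+r=d(\mathsf L)$. The group $L$ acts faithfully and isometrically on its $d$-dimensional quotient by a maximal compact subgroup, so $\dim L\le d(d+1)/2\le2^d-1$.

If $r\ge1$, then $\dim\mathsf L\le2^d-1+r\le2^dr\le K/2$. If $r=0$, use $d\le2^{d-1}$ and $d(d+1)/2\le\max\{10,2^{d-1}\}$. ∎

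Theorem A rests on part (ii) of the following strengthening of the locally compact model theorem. It transfers the constant $K$ to the model without loss, and it controls the defects at the same time.

**Theorem B.** *There is a quasi-model $f:G\to H$, with $H$ second countable and error set $\Delta$, and there are compact neighbourhoods $U,X$ of $1$, such that:*

*(i) $f^{-1}(U\Delta)\subset\Lambda^2$.*

*(ii) For every $h\in G$ and finite $D\subset\{\delta(g,h):g\in G\}$, there is $b\in\Delta^7$ such that $(D\cup bD^{-1})X$ is covered by $K$ compact sets $T$ with $T^{-1}T\subset X$.*

**Theorem C (sharpness).**

*(a) For every $n$ there is a $(2n+1)$-approximate subgroup for which every quasi-model with error set in a rigid subgroup $\mathbb R^N$ has $N\ge n$.*

*(b) For every $d\ge2$ there is an $O(d^{5/2}2^d)$-approximate subgroup for which every quasi-model into $L\times\mathbb Z^r$, with $L$ a connected Lie group, has $d(L)\ge d$.*

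*(c) In Theorem B(i), $\Lambda^2$ cannot be replaced by $\Lambda$.*

So the bound on $N$ is exact for all odd $K$, and the bound on $\dim\mathsf L$ is exact for all odd $K\ge21$. For even $K$ these bounds are within $1$ of optimal. The bound on $d(L)$ is optimal up to $O(\log\log K)$. In particular, the polylogarithmic bounds listed above do not extend to general approximate subgroups.

Our results are group-theoretic. We do not address the definability assertions of [H], or bound the number of translates in the commensurability.

### Standard facts used

**(S1)** [Ho, Chapter XV] If $T$ is a maximal compact subgroup of a connected Lie group $L$, then $L/T\cong\mathbb R^{d(L)}$ and $L\cong T\times\mathbb R^{d(L)}$ as manifolds. Hence $d(L)$ depends only on the underlying manifold. It is additive in extensions of connected Lie groups and unchanged by factoring out compact normal subgroups.

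**(S2)** [MZ, Ho] If $H$ is locally compact and $H/H^0$ is compact, then $H$ has a largest compact normal subgroup. The quotient by it is a Lie group with finitely many components. For any locally compact $H$ we set $d(H)=d(H^0/W_0)$, where $W_0$ is the largest compact normal subgroup of $H^0$.

**(S3)** Let $\Delta$ be a compact conjugation-invariant subset of a locally compact group. Then $C=\overline{\langle\Delta\rangle}$ has a largest compact subgroup $P$, and $C/P\cong\mathbb R^m\times\mathbb Z^l$. See the proof of [H, Proposition C.3], which rests on [GM, Theorem 3.20].

## 2. The locally compact model

We use an Ellis group, following [KP]. We give the construction in full because §2.3 needs its details.

### 2.1. The group

The space $\beta G$ of ultrafilters has the associative product $pq=\lim_{g\to p}gq$. Right multiplications, and left multiplications by elements of $G$, are continuous. Put $S=\bigcup_n\overline{\Lambda^n}$, and call a subset of $S$ bounded if it lies in one of the compact open sets $\overline{\Lambda^n}$.

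The definition of the product gives:

$(*)$ If two of $p,q,pq$ lie in $\overline{\Lambda^m}$ and $\overline{\Lambda^n}$ respectively, the third lies in $\overline{\Lambda^{m+n}}$.

So $S$ is a locally compact semigroup whose right multiplications are proper maps.

Since $S=G\overline\Lambda$, compactness gives a minimal nonempty closed $G$-invariant set $M\subset S$. It is a left ideal, and $Mx=M$ for each $x\in M$. The set $\{p\in M:px=x\}$ is a nonempty compact semigroup, so by the Ellis–Numakura lemma it contains an idempotent $e$.

As $M=Me$, we have $ye=y$ for all $y\in M$. The semigroup $\mathcal E=eM$ has identity $e$ and left inverses, so it is a group. It acts on the right of $M$ by homeomorphisms.

For open $O_1,O_2\subset M$, put $[O_1,O_2]=\{\alpha\in\mathcal E:O_1\alpha\cap O_2\ne\emptyset\}$. Set
$$O=M\cap\overline\Lambda,\qquad Q=[O,O].$$

**Lemma 2.1.** *There are a locally compact group $H$ and a surjective homomorphism $\theta:\mathcal E\to H$ such that:*

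*(a) $\theta(Q)$ is an open neighbourhood of $1$;*

*(b) $E\subset\mathcal E$ is bounded if and only if $\theta(E)$ is precompact;*

*(c) if a net $\alpha_i\in\mathcal E$ converges in $M$ to $z$, then $\theta(\alpha_i)\to\theta(ez)$.*

*Proof.* Give $\mathcal E$ the topology $\tau$ generated by the sets $[O_1,O_2]$, and write $\operatorname{cl}$ for $\tau$-closure. Translations and inversion permute these sets, so they are homeomorphisms.

Suppose $\alpha_i\to z$ in $M$ and $ez\in[O_1,O_2]$. Some $x\in M$ has $xe\in O_1$ and $xz\in O_2$, hence so does some $g\in G$ close to $x$. Eventually $(ge)\alpha_i=g\alpha_i\in O_2$, so $\alpha_i\in[O_1,O_2]$. Thus $\alpha_i\to ez$ in $\tau$. In particular, bounded $\tau$-closed sets are quasi-compact.

The set $Q$ is a symmetric neighbourhood of $e$, bounded by $(*)$. Since $\operatorname{cl}E\subset EQ$, closures of bounded sets are bounded.

Let $\mathcal N$ be the intersection of the closures of the neighbourhoods of $e$. It is symmetric and conjugation-invariant. If $a\in\mathcal N$ and $W$ is open, then $a\in\operatorname{cl}(w^{-1}W)$ for each $w\in W$. Hence $Wa\subset\operatorname{cl}W$, and so $(\operatorname{cl}W)a=\operatorname{cl}W$. It follows that $\mathcal N$ is a normal subgroup, and that both the interior and the complement of $\operatorname{cl}W$ are unions of its cosets. Such open sets separate distinct cosets.

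Let $\theta:\mathcal E\to H=\mathcal E/\mathcal N$ be the quotient map, which is open. Then $H$ is Hausdorff and locally compact, with separately continuous multiplication. By Ellis's theorem [E] it is a topological group.

Finally, a compact subset of $H$ is covered by finitely many translates of $\theta(Q)$, and $\theta^{-1}\theta(Q)\subset\operatorname{cl}Q$ is bounded. This completes (b). ∎

### 2.2. The quasi-homomorphism

Define
$$\pi(p)=\theta(epe)\quad(p\in S),\qquad f=\pi|_G,\qquad X=\overline{\theta(Q)}.$$
A pair $(x,y)\in M\times M$ is *proximal* if $qx=qy$ for some $q\in S$. Since $Mqx=M$, we can choose $q$ so that the common value is any prescribed point of $M$.

**Lemma 2.2.** *There is a compact, symmetric, conjugation-invariant set $\Delta\subset H$ such that:*

*(a) $\pi(y)\in\pi(x)\Delta$ for every proximal pair $(x,y)$;*

*(b) $\pi(pq)\in\pi(p)\pi(q)\Delta$ for $p,q\in S$;*

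*(c) for $p\in S$ and open $U\ni1$, we have $\pi(p')\in\pi(p)U\Delta$ for all $p'$ near $p$.*

*Proof.* Let $R$ be the closure of the set of proximal pairs. It is symmetric, and invariant under the diagonal actions of $G$ on the left and $\mathcal E$ on the right. Being closed, it is also invariant under $S$ on the left. So the condition $(x,x\alpha)\in R$ does not depend on $x\in M$. It defines a symmetric conjugation-invariant set $\Delta_0\subset\mathcal E$.

For a proximal pair $(x,y)$, some $g\in G$ has $gx,gy\in O$. By $(*)$, $x\in\overline{\Lambda^n}$ then implies $y\in\overline{\Lambda^{n+2}}$. This implication passes to $R$, so $\Delta_0$ is bounded. Put $\Delta=\overline{\theta(\Delta_0)}$.

If $(x,y)\in R$, then $(ex,ey)\in R$, so $\pi(y)\in\pi(x)\Delta$. This proves (a). The pair $(eqe,qe)$ is proximal, so $(peqe,pqe)\in R$. This proves (b).

For (c), let $p_i\to p$. Along a subnet, $ep_ie$ converges to some $z\in M$. The pairs $(p_ie,ep_ie)$ are proximal, so $(pe,z)\in R$. By Lemma 2.1(c), $\pi(p_i)\to\pi(z)\in\pi(p)\Delta$ along this subnet. Hence no net converging to $p$ has all its values outside the open set $\pi(p)U\Delta$. ∎

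By $(*)$ and Lemmas 2.1(b) and 2.2(b), $f$ is a quasi-model. Lemma 2.2(c), applied at points of $\mathcal E$, shows that $f(G)\Delta$ is dense in $H$.

### 2.3. The covering property

The next lemma adapts the argument that minimal proximal flows are weakly mixing [Gl].

**Lemma 2.3.** *Let $\Omega_1,\Omega_2\subset M\times M$ be open $G$-invariant sets containing proximal pairs $(x_1,y_1)$ and $(x_2,y_2)$. For every neighbourhood $U$ of $1$ in $H$, there are $(x,y)\in\Omega_1$ and $\beta\in\mathcal E$ with $(x,y\beta)\in\Omega_2$ and $\theta(\beta)\in U\Delta^7$.*

*Proof.* Choose a symmetric open $U_1\ni1$ with $U_1^2\subset U$. Choose an open neighbourhood $W$ of $x_2$ in $M$ with $W\times\{y_2\}\subset\Omega_2$ and $\pi(W)\subset\pi(x_2)U_1\Delta$.

Let $y_1\in\overline{\Lambda^k}$. By minimality and compactness, $\Lambda^kx_1$ is covered by finitely many translates $g_iW$. Put
$$\beta_i=eg_iy_2,\qquad w_i=g_iy_2\beta_i^{-1}.$$
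Then $ew_i=e$, so $y_1w_i=y_1$. Therefore some $g\in\Lambda^k$ close to $y_1$ satisfies $(x_1,gw_i)\in\Omega_1$ for all $i$, and also $f(g)\in\pi(y_1)U_1\Delta$.

Write $g^{-1}x_1=g_iz$ with $z\in W$. Then $(x_1,gw_i\beta_i)=gg_i(z,y_2)\in\Omega_2$. By Lemma 2.2,
$$\theta(\beta_i)=\pi(g_iy_2)\in f(g_i)\pi(x_2)\Delta^2\subset f(g_i)\pi(z)U_1\Delta^3\subset\pi(g_iz)U_1\Delta^4,$$
$$\pi(g_iz)\in f(g)^{-1}\pi(x_1)\Delta\subset U_1\pi(y_1)^{-1}\pi(x_1)\Delta^2\subset U_1\Delta^3.$$
Take $x=x_1$, $y=gw_i$ and $\beta=\beta_i$. ∎

**Proposition 2.4.** *The data $f,\Delta,X$ satisfy Theorem B(ii).*

*Proof.* Let $\Omega=\bigcup_{g\in G}(gO\times gO)$. We first make two observations.

(1) *If $(x,y)$ is proximal and $\gamma\in Q$, then $(x,y\gamma)\in\Omega$.*

Choose $z\in O$ with $z\gamma\in O$, and $q\in S$ with $qx=qy=z$. Every $g\in G$ close enough to $q$ maps $(x,y\gamma)$ into $O\times O$.

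(2) *Let $x,y\in M$, and let $E\subset\mathcal E$ be finite with $(x,y\gamma)\in\Omega$ for all $\gamma\in E$. Then $E=\bigcup_{a\in F}E_a$ with $E_a^{-1}E_a\subset Q$.*

Choose $g_\gamma\in G$ with $g_\gamma x,\,g_\gamma y\gamma\in O$. The ultrafilter $x$ contains each set $g_\gamma^{-1}\Lambda$, so these finitely many sets have a common element $t$. Then
$$t^{-1}y\gamma=(g_\gamma t)^{-1}g_\gamma y\gamma\in\Lambda O\subset FO.$$
The sets $E_a=\{\gamma\in E:a^{-1}t^{-1}y\gamma\in O\}$ are as required.

Now fix $h$ and $D$. The pair $x_0=he$, $y_0=ehe$ is proximal. For $g\in G$, the element $\sigma=(ege\cdot ehe)^{-1}eghe$ satisfies $\theta(\sigma)=\delta(g,h)$ and $eg\,x_0=eg\,y_0\sigma$. So $D$ lifts to a finite set $\tilde D\subset\mathcal E$ such that $(x_0,y_0\sigma)$, and hence $(y_0,x_0\sigma^{-1})$, is proximal for every $\sigma\in\tilde D$.

For finite $Q_0\subset Q$, put
$$\Omega_1=\{(x,y):(x,y\gamma)\in\Omega\ \text{ for all }\gamma\in\tilde DQ_0\},$$
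and define $\Omega_2$ in the same way from $\tilde D^{-1}Q_0$. These sets are open and $G$-invariant. By (1) they contain $(x_0,y_0)$ and $(y_0,x_0)$ respectively. For any neighbourhood $U$ of $1$, Lemma 2.3 gives $\beta$ with $\theta(\beta)\in U\Delta^7$ such that (2) applies to $(\tilde D\cup\beta\tilde D^{-1})Q_0$.

It remains to pass to a limit. Let $I=\tilde D\times Q\times\{+,-\}$. For $b\in H$, put
$$w_b(\sigma,\gamma,+)=\theta(\sigma\gamma),\qquad w_b(\sigma,\gamma,-)=b\,\theta(\sigma^{-1}\gamma).$$
Consider the following closed conditions on $(b,\kappa)\in H\times F^I$:

* $b\in U\Delta^7$, for each compact neighbourhood $U$ of $1$;
* $\kappa(i)=\kappa(j)$ implies $w_b(i)^{-1}w_b(j)\in X$, for each $i,j\in I$.

We have shown that any finitely many of them can be satisfied. By compactness, some $(b,\kappa)$ satisfies them all. Then $b\in\Delta^7$, and the closures of the sets $w_b(\kappa^{-1}(a))$, for $a\in F$, form the required cover. ∎

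### 2.4. Proof of Theorem B

The group $H$ is $\sigma$-compact. By the Kakutani–Kodaira theorem it has a second countable quotient by a compact normal subgroup, and (ii) passes to that quotient. We obtain (i) by adding a finite factor. This step is elementary and applies to any quasi-model defined on $G$.

Choose $n$ with $f^{-1}(X\Delta)\subset\Lambda^n$, and put $Y=\Lambda^n\setminus\Lambda^2$. Let $I\subset G$ be maximal such that the sets $i\Lambda$ are pairwise disjoint. Then $G=IF\Lambda$, and each left translate of $\Lambda$ contains at most one point of $I$.

Join distinct $j,j'\in IF$ when $j^{-1}j'\in\Lambda^{n+2}$. This graph has bounded degree, so it has a proper colouring with finitely many colours. Give each $y\in G$ the colour of some $j\in IF$ with $y\in j\Lambda$. Then $y$ and $yt$ have different colours for every $t\in Y$. Refine the colouring by also recording the colour of $y^{-1}$ and whether $y\in Y$. Now $y$ and $ty$ have different colours too.

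Identify the colours with the standard basis of $\mathbb F_5^m$. Let $c(y)$ be the colour of $y\ne1$, and put $c(1)=0$. Let $\Delta_c$ consist of the defects of $c$ and their negatives.

Suppose $c(t)\in\Delta_c$ with $t\in Y$. Comparing coordinate sums gives $c(t)+c(xy)=c(x)+c(y)$ for some $x,y$ with $x,y,xy\ne1$. So either $x\in Y$ and $c(xy)=c(y)$, or $y\in Y$ and $c(xy)=c(x)$. Both are impossible.

Thus $(f,c)$, with error set $\Delta\times\Delta_c$, satisfies (i) with $U=X\times\{0\}$. It satisfies (ii) with $X\times\mathbb F_5^m$ in place of $X$. ∎

## 3. A Brunn–Minkowski inequality with a discrete factor

The aim of this section is Proposition 3.5.

On a locally compact group $H$, let $\mu$ be a left Haar measure and $\nu$ its image under inversion. Write $d\mu=\rho\,d\nu$, where $\rho$ is the modular homomorphism.

Let $\Sigma\subset H$ be finite and nonempty. A quadruple $(\phi,\psi,u,v)$ of nonnegative functions in $C_c(H)$ is *$\Sigma$-admissible* if
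$$u(\sigma xy)\,v(\sigma xy)\ge\phi(x)\psi(y)\qquad(\sigma\in\Sigma,\ x,y\in H).$$
Let $c(H,\Sigma)$ be the largest $c$ such that all such quadruples satisfy
$$\nu(u)\mu(v)\ge c^2\,\nu(\phi)\mu(\psi).$$
We omit $\Sigma$ when $\Sigma=\{1\}$.

The averaging in the next lemma follows Jing, Tran and Zhang [JTZ]. See also Satomi [Sa].

**Lemma 3.1.** *Let $J\le H$ be a closed subgroup containing all conjugates of $\Sigma$, and put $c_J=\inf_{x\in H}c(J,x^{-1}\Sigma x)$.*

*(a) $c(H,\Sigma)\ge c_J$. In particular, $c(H)\ge c(J)\ge1$.*

*(b) Suppose $J$ is normal. For a $\Sigma$-admissible quadruple, put*
$$\bar\phi(xJ)=\int_J\phi(sx)\,d\nu_J(s),\qquad\bar\psi(xJ)=\int_J\psi(xs)\,d\mu_J(s),$$
*and define $\bar u$ like $\bar\phi$ and $\bar v$ like $\bar\psi$. Then $(\bar u\bar v)(pq)\ge c_J^2\,\bar\phi(p)\bar\psi(q)$ for $p,q\in H/J$. In particular, $c(H)\ge c(J)c(H/J)$.*

*Proof.* For fixed $x,y\in H$, the functions $\phi(xs),\psi(sy),u(xsy),v(xsy)$ of $s\in J$ are $x^{-1}\Sigma x$-admissible. Let $\Phi(x),\Psi(y),U(x,y),V(x,y)$ be their integrals against $\nu_J,\mu_J,\nu_J,\mu_J$ respectively. Then
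$$U(x,y)V(x,y)\ge c_J^2\,\Phi(x)\Psi(y).\tag{3.1}$$

(a) Normalize so that $\nu(\phi)=\mu(\psi)=1$. Put $\phi_0=\phi/\Phi$ where $\phi>0$, and $\phi_0=0$ elsewhere. Since $\Phi(xs)=\rho_J(s)\Phi(x)$, we have $\int_J\phi_0(xs^{-1})\,d\nu_J(s)\le1$. So for every $y$,
$$\int_HU(x,y)\phi_0(x)\,d\nu(x)=\int_Hu(xy)\int_J\phi_0(xs^{-1})\,d\nu_J(s)\,d\nu(x)\le\nu(u).$$
Thus $U/\Phi$ has expectation at most $\nu(u)$ under the probability measure $\phi\nu\otimes\psi\mu$. Symmetrically, $V/\Psi$ has expectation at most $\mu(v)$. Apply (3.1) and Cauchy–Schwarz. The bound $c(J)\ge1$ comes from the trivial subgroup.

(b) Substituting $s\mapsto x^{-1}sx$ shows that $\Phi(x)$ and $U(x,y)$ are the same positive multiple of $\bar\phi(xJ)$ and $\bar u(xyJ)$. Likewise, $\Psi(y)$ and $V(x,y)$ are the same positive multiple of $\bar\psi(yJ)$ and $\bar v(xyJ)$. These factors cancel in (3.1). The last assertion follows from Weil's quotient integral formula. ∎

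**Lemma 3.2.** *Let $H$ be a connected unimodular Lie group, $J$ a closed connected subgroup, and $k_t=\exp(tZ)$. If $(t,s)\mapsto k_ts$ is a diffeomorphism $\mathbb R\times J\to H$, then $c(H)\ge2c(J)$.*

*Proof.* Let $a,b:(0,1)\to\mathbb R$ be strictly increasing, and put $\Theta(\tau,s)=k_{a(\tau)}sk_{b(\tau)}$. The connected group $H$ acts on $H/J\cong\mathbb R$ by increasing maps, and $\Theta(\tau,s)$ sends $-b(\tau)$ to $a(\tau)$. An increasing map can do this for at most one $\tau$. So $\Theta$ is injective.

Contract a bi-invariant volume form on $H$ with the vector fields $s\mapsto Zs$ and $s\mapsto sZ$, and restrict to $J$. This gives a right-invariant and a left-invariant volume form on $J$ that agree at $1$. Use them to define $\nu_J$ and $\mu_J$. Wherever $a,b$ are $C^1$, the Haar measure of $H$ then pulls back under $\Theta$ to
$$w\,d\nu_J\,d\tau,\qquad w(\tau,s)=a'(\tau)+b'(\tau)\rho_J(s).$$
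The same computation gives $dt\,d\nu_J$ in the coordinates $k_ts$, and $dt\,d\mu_J$ in the coordinates $sk_t$.

Take an admissible quadruple with $\int\phi=\int\psi=1$. Let $a$ and $b$ be the quantile functions of the continuous probability densities
$$\Phi(t)=\int_J\phi(k_ts)\,d\nu_J(s),\qquad\Psi(t)=\int_J\psi(sk_t)\,d\mu_J(s).$$
They are strictly increasing. On an open set of full measure they are $C^1$, with $a'\Phi(a)=b'\Psi(b)=1$.

For such $\tau$, define $u_\tau=w\cdot(u\circ\Theta)$ and $v_\tau=w\rho_J^{-1}\cdot(v\circ\Theta)$ as functions on $J$. Since $w^2/\rho_J\ge4a'b'$, the quadruple
$$\bigl(2a'\phi(k_a\,\cdot),\ 2b'\psi(\cdot\,k_b),\ u_\tau,\ v_\tau\bigr)$$
is admissible on $J$. Hence $\nu_J(u_\tau)\mu_J(v_\tau)\ge4c(J)^2$.

Injectivity of $\Theta$ gives $\int_0^1\nu_J(u_\tau)\,d\tau\le\int u$ and $\int_0^1\mu_J(v_\tau)\,d\tau\le\int v$. Cauchy–Schwarz finishes the proof. ∎

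**Proposition 3.3.** *Every locally compact group $H$ satisfies $c(H)\ge2^{d(H)}$.*

The corresponding inequality for sets is proved in [JTZ], with a loss when the semisimple part has infinite centre. Wu and Yang [WY] recently obtained sharp Young inequalities without such a loss, including for $\widetilde{SL}_2(\mathbb R)$. We claim no novelty for the exponent, but give a direct proof of the form we need.

*Proof.* By Lemma 3.1 and (S2), we may assume that $H$ is a connected Lie group. We induct on dimension. By Lemma 3.1(b) and additivity of $d$, we may assume that $H$ has no nontrivial proper closed connected normal subgroup. The compact case is immediate, and $H=\mathbb R$ follows from Lemma 3.2. So suppose the Lie algebra $\mathfrak h$ is simple and noncompact.

We use the standard structure theory [Kn]. Write the Iwasawa decomposition as $H=\mathsf KJ$ with $J=\mathsf{AN}$, so that $d(J)=\dim J$. The centre of $\mathfrak k$ has dimension at most one. Hence $\mathsf K$ is the product of a compact group and $\mathbb R^j$ with $j\le1$, and $d(H)=\dim J+j$. If $j=0$, apply induction to $J$ and use Lemma 3.1(a).

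Suppose $j=1$, and let $\ell:\mathsf K\to\mathbb R$ be the projection. It suffices to find a proper closed connected subgroup $P\supset J$ with $P\cap\mathsf K$ noncompact. Indeed, $P\cong(P\cap\mathsf K)\times J$ as a manifold, so $d(P)\ge d(H)$ and induction applies.

*Real rank at least two.* The root space decomposition gives a restricted root $\alpha$ such that $d\ell$ is nonzero on $\mathfrak k\cap(\mathfrak m+\mathfrak h_\alpha+\mathfrak h_{-\alpha})$, where $\mathfrak m=\mathfrak z_{\mathfrak k}(\mathfrak a)$. Choose $0\ne Y\in\mathfrak a$ with $\alpha(Y)=0$, and choose the positive roots so that $Y$ is dominant. Let $P$ be the identity component of the parabolic subgroup whose Lie algebra is the sum of the nonnegative eigenspaces of $\operatorname{ad}Y$.

*Real rank one.* Put $\mathsf M=Z_{\mathsf K}(\mathfrak a)$. Then $\mathsf K/\mathsf M$ is a sphere of dimension $\dim J-1$. If $\dim J\ge3$, this sphere is compact and simply connected, so $\mathsf M$ is connected and noncompact. Take $P=\mathsf MJ$. If $\dim J=2$, then $\mathfrak h=\mathfrak{sl}_2(\mathbb R)$ and $\mathsf K\cong\mathbb R$. In this last case Lemma 3.2 gives $c(H)\ge2c(J)\ge8$ directly. ∎

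**Lemma 3.4.** *If a finite set $\Sigma\subset\mathbb Z^n$ is symmetric about some point and has affine dimension at least $r\ge1$, then $c(\mathbb Z^n,\Sigma)\ge2r$.*

*Proof.* We first recall an inequality of Matolcsi, Ruzsa, Shakan and Zhelezov [MRSZ], with the argument of [GMRSZ]. Let $w\ge0$ be a function on $\{0,1\}^r$, and let $\phi,\psi,\eta\ge0$ be finitely supported on $\mathbb Z^r$. If $\eta(\sigma+x+y)\ge w(\sigma)\sqrt{\phi(x)\psi(y)}$ for all $\sigma,x,y$, then
$$\textstyle\sum\eta\ \ge\ (\sum w)\sqrt{\sum\phi\,\sum\psi}.\tag{3.2}$$

Summing over the fibres of the last coordinate and using induction reduces this to $r=1$. By scaling and continuity, assume $w(0)=1$ and $w(1)=\lambda>0$. Writing $\{x\}$ for the fractional part, define functions on $\mathbb R$ by
$$\tilde\phi(x)=\lambda^{2\{x\}}\phi(\lfloor x\rfloor),\quad\tilde\psi(x)=\lambda^{2\{x\}}\psi(\lfloor x\rfloor),\quad\tilde\eta(x)=\lambda^{\{x\}}\eta(\lfloor x\rfloor).$$
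Then $\tilde\eta(x+y)\ge(\tilde\phi(x)\tilde\psi(y))^{1/2}$. The Prékopa–Leindler inequality gives $\int\tilde\eta\ge2(\int\tilde\phi\int\tilde\psi)^{1/2}$. Since $2\int_0^1\lambda^{2t}dt=(1+\lambda)\int_0^1\lambda^tdt$, this is (3.2).

Taking $\eta=\sqrt{uv}$ and using Cauchy–Schwarz, we get $c(\mathbb Z^r,\Sigma')\ge|\Sigma'|$ for every nonempty $\Sigma'\subset\{0,1\}^r$.

Now $\Sigma$ contains $2r$ points $p\pm v_i$, with $v_1,\dots,v_r\in\mathbb Q^n$ linearly independent. The matrix with $s_{ij}=1$ for $j\le i$ and $s_{ij}=-1$ for $j>i$ is invertible. So there are independent $e_j\in\mathbb Q^n$ with $v_i=\frac12\sum_js_{ij}e_j$. After a translation, our $2r$ points are distinct vertices of the cube spanned by the $e_j$.

Extend the functions by zero to the discrete group $\mathbb Q^n$, where translating $\Sigma$ does not change $c$. Then apply Lemma 3.1(a) to the subgroup $\bigoplus_j\mathbb Ze_j$. ∎

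**Proposition 3.5.** *Let $H^0\le B_0\le B$ be closed normal subgroups of a locally compact group $H$, with $B/B_0\cong\mathbb Z^n$. Let $\Sigma\subset B\cap\ker\rho$ be finite and nonempty. Suppose its image in $B/B_0$ is symmetric about a point and has affine dimension at least $r$. Then for every compact $T\subset H$,*
$$\mu(\Sigma T^{-1}T)\ge2^{d(H)}\max\{1,2r\}\,\mu(T).$$

*Proof.* Put $m=\max\{1,2r\}$ and
$$N=\ker\rho,\qquad J=B\cap N,\qquad J_0=B_0\cap N,\qquad N_0=H^0\cap N.$$
These are unimodular normal subgroups of $H$. We have
$$c(N_0)\,c(H/N)\ge2^{d(H)}.\tag{3.3}$$
Indeed, either $N_0=H^0$, or $H/N\cong\mathbb R$. In the second case $N_0/W_0$ is the kernel of a surjection $H^0/W_0\to\mathbb R$, so it is connected and has noncompact dimension $d(H)-1$. Proposition 3.3 and Lemma 3.1 give (3.3) in both cases.

Every $H$-conjugate $\Sigma'$ of $\Sigma$ satisfies the same hypotheses as $\Sigma$. Take a $\Sigma'$-admissible quadruple on $J$, and use bars for integrals over cosets of the open subgroup $J_0$. Apply the definition of $c(J_0)$ to $\phi(xs),\psi(sy),u(\sigma xsy),v(\sigma xsy)$. Since $J$ is unimodular, this gives
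$$(\bar u\bar v)(\bar\sigma+\bar x+\bar y)\ge c(J_0)^2\,\bar\phi(\bar x)\bar\psi(\bar y)$$
on the free abelian group $J/J_0$. Lemma 3.4, or the bound $c\ge1$ when $r=0$, yields $c(J,\Sigma')\ge m\,c(J_0)$. By Lemma 3.1(a),
$$c(N,\Sigma')\ge c_*:=m\,c(N_0).$$

Let $W\supset\Sigma T^{-1}T$ be open. Choose $\psi,v\in C_c(H)$ with $1_T\le\psi\le1$ and $0\le v\le1_W$, such that $v=1$ on $\Sigma(\operatorname{supp}\psi)^{-1}\operatorname{supp}\psi$. Put $\phi(x)=\psi(x^{-1})$ and $u=v$, and apply Lemma 3.1(b) to $N$. Bars now refer to the abelian group $H/N$. There $\bar\phi(q)=\bar\psi(q^{-1})$, and Weil's formula gives $\bar u=\rho^{-1}\bar v$. Hence
$$\bar v\ge c_*\rho^{1/2}\eta,\qquad\text{where }\ \eta(q)=\max_{p}\sqrt{\bar\psi(p)\bar\psi(pq)}.$$
The function $\eta$ is invariant under inversion, and $(\bar\phi,\bar\psi,\eta,\eta)$ is admissible on $H/N$. Therefore
$$\mu(W)\ge\int\bar v\ge c_*\int\frac{\rho^{1/2}+\rho^{-1/2}}2\,\eta\ge c_*\int\eta\ge c_*\,c(H/N)\,\mu(T).$$
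Conclude by (3.3) and outer regularity. ∎

## 4. Proof of Theorem A

We use the model $f:G\to H$ of §§2.2–2.3. It satisfies B(ii), and $f(G)\Delta$ is dense in $H$.

As in [H, §5], a quasi-model may be restricted to a finite index subgroup, and compact normal subgroups of its target may be factored out. It may also be restricted to $f^{-1}(H')$, for an open subgroup $H'$ containing all its defects. Indeed, $f(g)H'=f(g')H'$ holds exactly when $f(g^{-1}g')\in H'$. So $f^{-1}(H')$ is a subgroup, and each bounded set meets finitely many of its cosets.

**Step 1: the numerical bound.** Let $C=\overline{\langle\Delta\rangle}$ and $B=\overline{H^0C}$. Apply (S3) in the totally disconnected group $H/H^0$. It gives a closed normal subgroup $B_0$ of $H$ with $B_0/H^0$ compact and $B/B_0\cong\mathbb Z^n$. By (S3) the normal subgroup $C$ is unimodular, so $C\subset\ker\rho$.

For $h\in G$, let $r(h)$ be the rank of the subgroup of $B/B_0$ generated by the images of the defects $\delta(g,h)$, $g\in G$. We claim that
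$$2^{d(H)}\max\{1,2r(h)\}\le K.\tag{4.1}$$

Choose a finite set $D$ of these defects that attains this rank and contains $1=\delta(1,h)$. Take $b$ from B(ii), and put $\Sigma=D\cup bD^{-1}\subset C$. The image of $\Sigma$ in $B/B_0$ is symmetric about half the image of $b$, and has affine dimension at least $r(h)$. One of the covering sets $T$ in B(ii) has $K\mu(T)\ge\mu(\Sigma X)>0$. Since $\Sigma X\supset\Sigma T^{-1}T$, Proposition 3.5 gives (4.1).

**Step 2: a Lie target.** In the totally disconnected group $H/B_0$, the centralizer of the finitely generated discrete normal subgroup $B/B_0$ is open. Choose a compact open subgroup $U/B_0$ of this centralizer. Then $U$ is open and normal in $UB$, we have $UB/U\cong B/B_0$, and $U/H^0$ is compact.

Let $W$ be the largest compact normal subgroup of $U$. It is normal in $UB$, and $UB/W$ is a Lie group. Its identity component $L_0=H^0W/W$ has finite index in $U/W$, and $d(L_0)=d(H)$.

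The largest compact subgroup of $C$ is normal in $H$ and lies in $B_0$, so it equals $C\cap W$. Thus $A=CW/W$ is a closed normal subgroup of $UB/W$, isomorphic to $\mathbb R^m\times\mathbb Z^l$.

We now argue as in [H, Lemma C.2]. The image of $\langle\Delta\rangle$ is dense in $A$ and consists of points with bounded conjugacy classes. So $L_0$ acts on $A^0$ through a bounded linear group, and preserves a Euclidean norm. Being connected, $L_0$ preserves each coset of $A^0$ in $A$. It acts on that coset by affine isometries with a bounded orbit, and therefore fixes the circumcentre of the orbit.

Lifting a basis of $A/A^0$ to fixed points gives $A=A^0\times Z$, with $Z\cong\mathbb Z^l$ central in the open subgroup $L_1=L_0Z$. We obtain a quasi-model $f_1:\Gamma_1\to L_1$ with error set in $A$.

**Step 3: reduction to the defects of one element.** The group $L_1/L_0$ is discrete, finitely generated and abelian, and the error set has finite image in it. For $h\in\Gamma_1$, let $E_h\le L_1/L_0$ be generated by the images of $\delta(g,h)$, $g\in\Gamma_1$. Only finitely many subgroups $E_h$ occur.

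For each such subgroup $E$, let $q:\Gamma_1\to(L_1/L_0)/E$ be the map induced by $f_1$. The set
$$\Gamma_E=\{h:E_h\subset E\}=\{h:q(gh)=q(g)+q(h)\text{ for all }g\in\Gamma_1\}$$
is a subgroup, as the second description shows. These finitely many subgroups cover $\Gamma_1$. By B. H. Neumann's lemma [N], one of them has finite index. Fix such an $E=E_h$, and let $r$ be its rank.

The map $L_1/L_0\to UB/U\cong B/B_0$ has finite kernel, so $r\le r(h)$. By (4.1),
$$2^{d(L_0)}\max\{1,2r\}\le K.\tag{4.2}$$

Let $L_2$ be the preimage of $E$ in $L_1$. It is open and contains all defects of $f_1|_{\Gamma_E}$. So $f_1$ restricts to a quasi-model $\Gamma\to L_2$, where $\Gamma=\Gamma_E\cap f_1^{-1}(L_2)$.

**Step 4: splitting.** The group $Z\cap L_2$ maps onto $E$. Write $Z\cap L_2=Z'\times\mathbb Z^r$, where $Z'$ is the preimage of the torsion subgroup of $E$. Then $L_2=L_0Z'\times\mathbb Z^r$, and the error set lies in $A^0Z'\times\mathbb Z^r$. Put
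$$L_3=\bigl(L_0Z'\times(Z'\otimes\mathbb R)\bigr)\big/\{(z,-z):z\in Z'\}.$$
This is a connected Lie group containing $L_0Z'$ as a closed subgroup. The quotient $L_3/L_0$ is a torus, so $d(L_3)=d(L_0)$. The image $V_3$ of $A^0\times(Z'\otimes\mathbb R)$ is a rigid subgroup containing $A^0Z'$. The error set remains conjugation-invariant, since only central elements have been added.

Let $L$ be the quotient of $L_3$ by its largest compact normal subgroup, and let $V$ be the isomorphic image of $V_3$. The resulting quasi-model $\Gamma\to L\times\mathbb Z^r$ has error set in $V\times\mathbb Z^r$, and (4.2) is the required inequality.

**Step 5: density.** The group $L/V$ is a quotient of the connected group $L_3/V_3\cong L_1/A$. So it suffices to show that $\Gamma$ has dense image in $L_1/A$.

Take a nonempty precompact open subset $O'$ of the preimage of $L_1$ in $H$. The set $Y=f^{-1}(O'\Delta)$ is a bounded subset of $\Gamma_1$, so finitely many cosets of $\Gamma$ cover it. Since $f(G)\Delta$ is dense in $H$, the closure of the image of $Y$ in $L_1/A$ has nonempty interior. Hence the closure of the image of $\Gamma$ is an open subgroup, and so equals $L_1/A$. ∎

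## 5. Proof of Theorem C

### (a) The number of quasimorphisms

The example is modelled on Rolli's quasimorphisms [Rol]. Let
$$G=\langle b,c,a_1,\dots,a_n\mid z_i:=a_i^3\text{ is central for each }i\rangle.$$
Abelianizing shows that $Z=\langle z_1,\dots,z_n\rangle\cong\mathbb Z^n$. The quotient $G/Z$ is the free product of two copies of $\mathbb Z$ and $n$ copies of $\mathbb Z/3$.

Let $\Lambda$ consist of $1$ and the reduced words in the syllables $b^k,c^k$ ($k\ne0$) and $a_i^{\pm1}$. It is symmetric and maps bijectively to $G/Z$. When two reduced words are multiplied, syllables cancel in pairs, and then at most one pair merges. As $a_i^{\pm2}=z_i^{\pm1}a_i^{\mp1}$, we get
$$\Lambda^2\subset\{1,z_1^{\pm1},\dots,z_n^{\pm1}\}\Lambda.$$
So $\Lambda$ is a $(2n+1)$-approximate subgroup, and bounded subsets of $Z$ are finite.

Let $f:\Gamma\to H$ be a quasi-model with error set $\Delta$ in a rigid subgroup $A\cong\mathbb R^N$. Let $\varphi:\Gamma\to H/A$ be the induced homomorphism, and let $E$ be the compact closure of $\varphi(\Lambda\cap\Gamma)$. Suppose $k$ cosets of $\Gamma$ cover $\Lambda$, and put $m=k!$.

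If the first and last syllables of $w\in\Lambda$ come from different factors, then $\langle w\rangle\subset\Lambda$, and so $w^m\in\Gamma$. For positive multiples $j$ of $m$, it follows that
$$\Gamma\ni(ba_i)^j(a_ic)^j=z_iw_j,\qquad w_j=(ba_i)^{j-1}\,b\,a_i^{-1}c\,(a_ic)^{j-1}.$$
Also $\langle w_j\rangle\subset\Lambda$. Thus $z_i^m=(z_iw_j)^mw_j^{-m}\in\Gamma$.

The pair $\bigl(\varphi((ba_i)^m),\varphi((a_ic)^m)\bigr)$ generates a precompact cyclic subgroup of $(H/A)^2$. So $\varphi(z_iw_j)$ comes arbitrarily close to $1$ as $j$ varies. For fixed $s\in\mathbb Z$ we have $\varphi(z_i^{ms})\in\varphi(z_iw_j)^{ms}E$ for all these $j$, and hence $\varphi(z_i^{ms})\in E$. Therefore $Z_m=\langle z_1^m,\dots,z_n^m\rangle\cong\mathbb Z^n$ has precompact image in $H/A$.

For $z\in Z_m$, write $f(z)=y(z)a(z)$, with $a(z)\in A$ and $y(z)$ in a fixed compact set. Rigidity gives
$$|a(zz')|\le|a(z)|+|a(z')|+O(1).$$
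So $a$ maps the word ball of radius $R$ in $Z_m$ into a Euclidean ball of radius $O(R)$.

If $|a(z)-a(z')|\le1$, then $f(zz'^{-1})\in f(z)f(z')^{-1}\Delta$ lies in a fixed compact set. So $zz'^{-1}$ lies in a fixed bounded, hence finite, subset of $Z$. Counting gives $R^n=O(R^N)$, and thus $N\ge n$. ∎

### (b) The noncompact dimension

Let $G=SO(d)\ltimes\mathbb R^d$ and $\Lambda=\{g:|g(0)|\le1\}$. By Rogers [Rog], a Euclidean ball of radius $2$ is covered by $O(d^{5/2}2^d)$ unit balls. So $\Lambda$ is an $O(d^{5/2}2^d)$-approximate subgroup.

Let $(f_L,q):\Gamma\to L\times\mathbb Z^r$ be a quasi-model. The subgroup $\Gamma\cap SO(d)$ has finite index in the divisible group $SO(d)$, so it equals $SO(d)$. The subgroup $\Gamma\cap\mathbb R^d$ is nonzero and rotation-invariant. Hence $\Gamma=G$.

Every translation is conjugate to its inverse, so $q$ is bounded on $\mathbb R^d$. Thus a subset of $\mathbb R^d$ is bounded exactly when its image under $f_L$ is precompact.

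Let $T$ be a maximal compact subgroup of $L$, and give $L/T$ an invariant Riemannian metric. Since $f_L(y-x)\in f_L(x)^{-1}f_L(y)\Delta_L$ for a compact set $\Delta_L$, the map $x\mapsto f_L(x)T$ is a coarse embedding of $\mathbb R^d$.

The space $L/T$ is homogeneous and contractible, hence uniformly contractible. Extending from $\mathbb Z^d$ over the skeleta of the unit cubes gives a continuous coarse embedding of $\mathbb R^d$ into $L/T$, which is homeomorphic to $\mathbb R^{d(L)}$. If $d(L)<d$, the Borsuk–Ulam theorem gives antipodal points with equal images on arbitrarily large spheres. This is a contradiction. ∎

### (c) The exponent

Let $\Lambda\subset\mathbb Z$ consist of $0$ and the odd integers. It is a $2$-approximate subgroup with $\Lambda+\Lambda=\mathbb Z$, so any quasi-model $f$ on $\mathbb Z$ has precompact image. For any neighbourhood $U$ of $1$, there are therefore distinct even integers $x,y$ with $f(x)^{-1}f(y)\in U$. Then $y-x\in f^{-1}(U\Delta)\setminus\Lambda$. ∎
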